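\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\fr}{\mathrm f}
\newcommand{\wi}{\mathrm w}

\title{The random-cluster model on nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random-cluster model with $1\le q\le 2$ on an arbitrary nonamenable transitive graph. We prove that the free and wired critical points agree, that the free model has a phase with infinitely many infinite clusters, and that the triangle condition holds, with mean-field exponents for the susceptibility and the critical cluster volume. When the graph is unimodular and $q<2$, we prove that the wired percolation probability is of order $p-p_c$, so that the phase transition is continuous. For every $q>2$, both continuity and the equality of the critical points fail on trees.

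The main tool is a four-point inequality, valid on every graph, that bounds the extent to which one connection can obstruct another. It also gives a short new proof that $p_c<p_u$ for Bernoulli percolation on nonamenable transitive graphs.
\end{abstract}

\section{Introduction}

In \cite{Htrees}, Hutchcroft showed that percolation and the Ising model on a product of regular trees have continuous phase transitions with mean-field exponents, extending work of Kozma \cite{Kozma}. He also showed that percolation on such a product has a non-uniqueness phase. These models are the cases $q=1$ and $q=2$ of the random-cluster model, and both are now understood on many more graphs. Hutchcroft \cite{HIsing} proved that the Ising transition is continuous on every nonamenable unimodular transitive graph. A recent preprint of OpenAI \cite{OpenAI} proves the non-uniqueness conjecture of Benjamini and Schramm \cite{BS}, and the triangle condition, for percolation on every nonamenable quasi-transitive graph. These works use random currents and the BK inequality respectively, and neither tool is available for other values of $q$.

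In this paper we treat the whole range $1\le q\le 2$. Throughout, $G=(V,E)$ is a connected, locally finite, transitive graph of degree $D$ with a root $0$. We assume that $G$ is \textbf{nonamenable}, meaning that its simple random walk operator $P$ has norm $\rho<1$ on $\ell^2(V)$. Let $\phi^\fr_p$ and $\phi^\wi_p$ be the free and wired random-cluster measures with cluster weight $q$; see \cite{Grimmett,HJL} for background. We write $K_x$ for the cluster of $x$, write $\theta^\fr(p)$ and $\theta^\wi(p)$ for the probabilities that $K_0$ is infinite, and write $p_c^\wi\le p_c^\fr$ for the critical points. Put
\[
p_c=p_c^\fr,\qquad \tau_p(x,y)=\phi_p^\fr(x\lra y),\qquad \chi_p=\sum_x\tau_p(0,x),
\]
and let $T_p$ be the matrix with entries $\tau_p(x,y)$.

\begin{thm}[Non-uniqueness]\label{thm:nonunique}
Let $G$ be a nonamenable transitive graph and let $1\le q\le2$. Then $p_c^\wi=p_c^\fr$, and there exists $p_1>p_c$ such that $T_{p_1}$ is bounded on $\ell^2(V)$. For every $p_c<p\le p_1$ there are infinitely many infinite clusters $\phi_p^\fr$-almost surely.
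\end{thm}

We write $\asymp$ for equality up to positive multiplicative constants depending on $G$ and $q$.

\begin{thm}[Triangle condition]\label{thm:triangle}
Let $G$ be a nonamenable transitive graph and let $1\le q\le2$. Then $\sum_{x,y}\tau_{p_c}(0,x)\tau_{p_c}(x,y)\tau_{p_c}(y,0)<\infty$, and
\[
\chi_p\asymp(p_c-p)^{-1}\quad\text{as }p\nearrow p_c,\qquad\qquad
\phi^\fr_{p_c}(|K_0|\ge n)\asymp n^{-1/2}\quad\text{as }n\to\infty.
\]
\end{thm}

Recall that $G$ is \textbf{unimodular} if it satisfies the mass-transport principle, as every Cayley graph does.

\begin{thm}[Continuity]\label{thm:continuity}
Let $G$ be a nonamenable unimodular transitive graph and let $1\le q<2$. Then $\theta^\wi(p_c)=0$, and
\[
\theta^\fr(p)\asymp\theta^\wi(p)\asymp p-p_c\qquad\text{as }p\searrow p_c.
\]
\end{thm}

\begin{remark}
For $q=1$ these theorems follow from \cite{OpenAI}, whose results we do not use. For $q=2$, Theorem~\ref{thm:triangle} contains the bubble condition, which was proved for highly nonamenable graphs by Schonmann \cite{Schonmann} and for products of trees in \cite{Htrees}. For $1<q<2$ we know of no earlier proof that $\theta^\wi(p_c^\wi)=0$, even on a product of two trees. In the unimodular case it was known that $\theta^\fr(p_c^\fr)=0$ for all $q\ge1$ \cite{HJL}, but this also holds when the transition is of first order.
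\end{remark}

\begin{remark}
The ranges of $q$ in Theorems~\ref{thm:nonunique} and~\ref{thm:continuity} cannot be extended upwards. On a regular tree with $q>2$ one has $p_c^\wi<p_c^\fr$ and $\theta^\wi(p_c^\wi)>0$, while for $q=2$ one has $\theta^\wi(p)\asymp(p-p_c)^{1/2}$; see \cite{Haggstrom} and \cite[Chapter 10]{Grimmett}.
\end{remark}

\begin{question}
Is $\theta^\wi(p_c^\wi)>0$ for every $q>2$ on every nonamenable transitive graph? For $1<q\le 2$, does the wired model always have a non-uniqueness phase?
\end{question}

\subsection{Two inequalities}

The proofs rest on two inequalities for finite graphs. Given couplings $J_e\in[0,\infty]$, put $p_e=1-e^{-qJ_e}$ and
\[
\phi(\omega)\propto q^{k(\omega)}\prod_e p_e^{\omega_e}(1-p_e)^{1-\omega_e},
\]
where $k(\omega)$ is the number of clusters. Let $\tau(x,y)=\phi(x\lra y)$. We regard a missing edge as an edge with coupling zero. The first inequality extends those of Griffiths, Hurst and Sherman \cite{GHS} and Lebowitz \cite{Lebowitz} from $q=2$ to $1\le q\le2$.

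\begin{thm}\label{thm:GHS}
Let $1\le q\le2$. For all vertices $o,x,y,z$, the quantity $\tau(x,y)-\tau(x,o)\tau(o,y)$ is a non-increasing function of $J_{oz}$.
\end{thm}

Let $ux|yz$ be the event that $u\lra x$ and $y\lra z$, but $u\not\lra y$. Its probability is at most $\tau(u,x)\tau(y,z)$. The second inequality says that this bound is nearly attained whenever exchanging $x$ and $y$ makes the product much smaller.

\begin{thm}[Four-point inequality]\label{thm:four}
There is a universal constant $C$ with the following property. Let $1\le q\le2$, let $u,x,y,z$ be vertices, and suppose that $S=\sqrt{\tau(u,x)\tau(y,z)\tau(u,y)\tau(x,z)}$ is positive. Then
\[
\tau(u,x)\tau(y,z)-\phi(ux|yz)\le CS\log^3(e/S).
\]
\end{thm}

For $q=1$, this is a four-point relative of Gladkov's inequality $\phi(x\lra y\lra z)^2\le8\tau(x,y)\tau(y,z)\tau(z,x)$ \cite{Gladkov}, which suggested it to us.

We apply Theorem~\ref{thm:four} as follows. Consider the chain of pivotal edges leading from $u$ to a random target. A short random walk from a vertex of $K_u$ typically ends at a vertex $y$ whose connections are hardly obstructed by $K_u$. At such a place the chain may continue to $y$ or to a neighbour of $y$, and by nonamenability this choice reveals a definite amount of information about the target. The total information is limited, so the number of such places is limited too.

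\begin{remark}
Several steps follow earlier work. The comparison of $\|T_p\|$ with $(p_c-p)^{-1}$ is due to Hutchcroft \cite{Hhyp}. It is also the last step of \cite{OpenAI}, where paths of random walks are likewise inserted into clusters. We use the method of Aizenman and Newman \cite{AN} for the susceptibility, the relative entropy method of \cite{DM,Htri} for the volume, and the extrapolation method of \cite{AF}. The measure-valued martingales in Sections~\ref{sec:ineq} and~\ref{sec:exponents} are localization schemes in the sense of \cite{CE}.
\end{remark}

\section{Proof of the inequalities}\label{sec:ineq}

In this section all graphs are finite and $1\le q\le2$. We use without comment the FKG inequality, monotonicity in the couplings, and the Markov property \cite[Chapter 3]{Grimmett}. For a set of vertices $W$, let $\tau^W\le\tau$ be the two-point function of the graph with $W$ deleted, taken to be zero if either argument is in $W$. The Markov property gives
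\begin{equation}\label{eq:Markov}
\phi(ux|yz)=\phi\bigl[\one(x\in K_u)\tau^{K_u}(y,z)\bigr].
\end{equation}
Write $\partial_{ab}=\partial/\partial J_{ab}$. Adding an edge between $a$ and $b$ with a small coupling and expanding to first order gives
\begin{equation}\label{eq:derivative}
\partial_{ab}\tau(x,y)=\phi(xa|yb)+\phi(xb|ya)+(q-1)\Cov(\one_{x\lra y},\one_{a\lra b})=\partial_{xy}\tau(a,b).
\end{equation}

Call an edge $e$ \textbf{undecided} if $0<J_e<\infty$. For such an edge we have $\phi=(1-t)\phi_0+t\phi_1$, where $t=\phi(e\text{ is open})$ and $\phi_0,\phi_1$ are the measures with $J_e=0$ and $J_e=\infty$. As $J_e$ increases from $0$ to $\infty$, the parameter $t$ increases from $0$ to $1$, and every probability is an affine function of $t$. In this section, primes denote derivatives in $t$. Given a vertex $o$, let $O$ be the set of vertices joined to $o$ by paths of infinite couplings. An edge is \textbf{active at $o$} if it is undecided and has exactly one endpoint in $O$. For the purposes of connectivity, that endpoint may be replaced by $o$. If no edge is active at $o$ then $K_o$ has vertex set $O$ almost surely.

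\begin{proof}[Proof of Theorem~\ref{thm:GHS}]
Define
\[
m_x=\tau(x,o),\qquad U_{xy}=\tau(x,y)-m_xm_y,\qquad F_{xy}=\phi(x\lra y\not\lra o).
\]
By \eqref{eq:derivative},
\begin{equation}\label{eq:R}
R_{xy}:=\partial_{oy}m_x=(q-1)U_{xy}+(2-q)F_{xy}.
\end{equation}
We must show that
\[
\Theta:=\partial_{oz}U_{xy}=\phi(xz|yo)+\phi(yz|xo)+(q-1)\Cov(\one_{x\lra y},\one_{z\lra o})-m_xR_{yz}-m_yR_{xz}
\]
is non-positive. We prove this for all $x,y,z$ by induction on the number of undecided edges. If no edge is active at $o$, then the covariance vanishes, $R=F$, and $\phi(xz|yo)=m_yF_{xz}$, so that $\Theta=0$.

Otherwise, take an active edge with outer endpoint $v$ and vary its parameter $t$. For any $a,b$, the value of $U'_{ab}$ at $t=0$ is a positive multiple of $\partial_{ov}U_{ab}$ computed in $\phi_0$, and this is non-positive by induction. Since $U''_{ab}=-2m_a'm_b'\le0$, we have $U'_{ab}\le0$ for all $t$. We also have $F'_{ab}\le0$, since $F_{ab}$ is the expectation of the decreasing function $\tau^{K_o}(a,b)$, which does not depend on $t$. Both coefficients in \eqref{eq:R} are non-negative, so $R'_{ab}\le0$.

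Now $R_{ab}=\ell_{ab}-(q-1)m_am_b$ and
\[
\Theta=\ell-(q-1)\tau(x,y)m_z-m_x\ell_{yz}-m_y\ell_{xz}+2(q-1)m_xm_ym_z,
\]
where $\ell$ and $\ell_{ab}$ are affine in $t$. Differentiating twice and collecting terms gives
\[
\Theta''=-2\bigl[(q-1)U'_{xy}m_z'+R'_{xz}m_y'+R'_{yz}m_x'\bigr]\ge0.
\]
Thus $\Theta$ is convex. It is non-positive at $t=0$ and $t=1$ by induction, and hence for all $t$.
\end{proof}

\begin{corollary}\label{cor:GHS}
Each $R_{xy}$ is non-increasing in the couplings at $o$. In particular, $m_x$ is concave along any line on which these couplings are non-decreasing and the others are fixed. Moreover,
\begin{gather}
F_{xy}\le R_{xy}\le\tau^{\{o\}}(x,y),\qquad\qquad \partial_{ab}m_x\le R_{xa}m_b+R_{xb}m_a,\label{eq:GHS}\\
\partial_{ab}\tau(x,y)\le\tau(x,a)\tau(b,y)+\tau(x,b)\tau(a,y).\label{eq:Lebowitz}
\end{gather}
\end{corollary}

\begin{proof}
Both $U$ and $F$ are non-increasing in the couplings at $o$, and both equal $\tau^{\{o\}}$ when these couplings vanish. Also $F\le U$ by FKG. The second inequality in \eqref{eq:GHS} holds because $\partial_{ab}m_x=\partial_{ox}\tau(a,b)\le\partial_{ox}(m_am_b)$. Taking $o=y$ gives \eqref{eq:Lebowitz}.
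\end{proof}

To prove the four-point inequality we explore alternately from $u$ and from $z$, keeping the two connection probabilities below comparable levels.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Write
\[
a=\tau(u,x),\quad b=\tau(y,z),\quad c=\tau(x,z),\quad d=\tau(u,y),\quad \kappa=\tau(u,z),\quad I=ab-\phi(ux|yz).
\]
By FKG, the quantities $\tilde c=c-a\kappa$ and $\tilde d=d-b\kappa$ are non-negative, and $I$ is at most the probability that all four vertices are connected. Hence $I\le\min\{ab,c,d\}$. Let $H(\alpha,\gamma;M,N)$ be the statement that
\[
I\le M(\alpha\tilde c+\gamma\tilde d)+N\alpha\gamma\kappa\qquad\text{in every model with $a\le\alpha$ and $b\le\gamma$.}
\]
We only consider levels with $1/2\le\alpha/\gamma\le2$. If $\max\{\alpha,\gamma\}\ge1$ then $H(\alpha,\gamma;1,2)$ holds, since $I\le\min\{c,d\}$. We claim that for $\alpha,\gamma,\eta\in(0,1]$,
\begin{equation}\label{eq:step}
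H\bigl(2\alpha,(1+\eta)\gamma;M,N\bigr)\ \Longrightarrow\ H\Bigl(\alpha,\gamma;\,(1+\eta)M+4N+\frac8\eta,\,(1+\eta)N+\frac4\eta\Bigr).
\end{equation}

Start from a model with $a\le\alpha$ and $b\le\gamma$. We modify it randomly until one of the following holds:
\[
\text{(i) } a=2\alpha,\qquad\text{(ii) } d\ge\eta\gamma,\qquad\text{(iii) no edge is active at $u$.}
\]
If none holds, choose an edge active at $u$, with parameter $t$. Let $t_1>t$ be the least parameter at which (i) or (ii) would hold, with $t_1=1$ if there is none. Replace $t$ by $t_1$ with probability $t/t_1$, and by $0$ otherwise. Each step either decides an edge or ends the process. We mark the final values with a star.

Every probability is a martingale under this process. As functions of $t$, the quantity $I$ is convex and the quantities $\tilde c,\tilde d$ are concave. Theorem~\ref{thm:GHS} with $o=u$ shows that $\tilde c$ is non-increasing, so $a\tilde c$ is concave too. Therefore
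\[
I\le\E I_*,\qquad \E[a_*\tilde c_*]\le\alpha\tilde c,\qquad \E\tilde d_*\le\tilde d,\qquad \E[a_*\kappa_*]\le\E c_*\le\tilde c+\alpha\kappa.
\]
Only edges touching the final set $O$ have been changed, so in the final model $\phi_*(y\lra z\not\lra u)\le b$. Thus $b_*\le b+d_*$. Either the process stops at once or $d_*\le\eta\gamma$, so in both cases $a_*\le2\alpha$ and $b_*\le(1+\eta)\gamma$.

If (iii) holds and (ii) does not, then $d_*=0$ and $I_*\le0$. The probability of (ii) is at most $d/(\eta\gamma)$, and $I_*\le4\alpha\gamma$ always. On (i) we use the hypothesis of \eqref{eq:step}. Altogether,
\[
I\le\frac{4\alpha}\eta(\tilde d+\gamma\kappa)+M\alpha\tilde c+(1+\eta)M\gamma\tilde d+(1+\eta)N\gamma(\tilde c+\alpha\kappa),
\]
which proves \eqref{eq:step}. Exchanging $(u,x)$ with $(z,y)$ gives the same implication with the roles of the two levels reversed.

Suppose that $a=b=\lambda$, and let $n=\lceil\log_2(2/\lambda)\rceil$ and $\eta=1/n$. Starting from $(\lambda,\lambda)$, apply the two implications alternately. After every second step the levels are equal, and within $2n$ steps one of them is at least $1$. We obtain $H(\lambda,\lambda;Cn^3,Cn^2)$, and hence $I\le Cn^3(ac+bd)$.

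For the general case, replace one of the four vertices by a new leaf attached to it. The new edge is open independently of the others, with any desired probability $s$, and both $I$ and $S$ are multiplied by $s$. Doing this at $x$ or $y$, with some $s\ge S$, we can arrange that $ac=bd$. Doing it next at $u$ or $z$, we can also arrange that $a=b$. Since originally $a,b\ge S^2$, the common value is at least $S^3$. The previous paragraph now gives $I/S\le C\log^3(e/S)$.
\end{proof}

\section{Proof of non-uniqueness}\label{sec:nonunique}

We return to $G$, fix $1\le q\le2$, and write $p=1-e^{-q\beta}$ and $p_c=1-e^{-q\beta_c}$. Comparison with percolation shows that $0<\beta_c<\infty$. Our one substantial input is the sharpness of the phase transition, in the form proved by Hutchcroft \cite{Hexp} following Duminil-Copin, Raoufi and Tassion \cite{DRT}. For every transitive graph and $q\ge1$, it states that
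\begin{equation}\label{eq:sharp}
\chi_p<\infty\quad\text{for }p<p_c^\fr,\qquad\qquad\theta^\fr(p)\ge c(p-p_c^\fr)\quad\text{for $p\ge p_c^\fr$, for some $c>0$.}
\end{equation}

From now on $\phi$ is the free measure, and $\beta\in[\beta_c/2,\beta_c]$ unless stated otherwise. The constants $c,C$ are positive, depend only on $G$ and $q$, and may change from line to line. Free connection probabilities are increasing limits of their finite-volume versions. They are therefore left-continuous in $\beta$, and they satisfy \eqref{eq:Markov} and Theorem~\ref{thm:four}. By FKG, $\tau^W(x,y')\le C\tau^W(x,y)$ for adjacent $y,y'\notin W$. Unlabelled norms are $\ell^2$ norms.

\begin{lemma}\label{lem:diagrams}
For all vertices $u,x,y,z$ and every finite set $W$,
\begin{align}
\tau(y,z)-\tau^W(y,z)&\le C\sum_{v\in W}\tau(y,v)\tau(v,z),\label{eq:deletion}\\
\phi(x,y\in K_u)&\le C\sum_v\tau(u,v)\tau(v,x)\tau(v,y).\label{eq:tree}
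\end{align}
\end{lemma}

\begin{proof}
We may work in finite volume. For \eqref{eq:deletion}, integrate \eqref{eq:Lebowitz} as the couplings of the edges touching $W$ increase from $0$ to $\beta$.

For \eqref{eq:tree}, explore $K_u$ by repeatedly examining an edge from the discovered set to an undiscovered vertex $v$. Given the past, the law is a random-cluster measure in which the discovered set is merged into one vertex $o$. Let $t\ge p/q$ be the conditional probability that the edge is open, and let $\Delta_x$ be the difference between the values of $m_x$ for the two outcomes. By \eqref{eq:GHS}, $t\Delta_x\le\beta\tau(v,x)$. By orthogonality of martingale increments, $\phi(x,y\in K_u)-\tau(u,x)\tau(u,y)$ is the expected sum of $t(1-t)\Delta_x\Delta_y$ over all steps. The expected number of steps towards $v$ is at most $C\tau(u,v)$, and \eqref{eq:tree} follows.
\end{proof}

We next bound the information carried by the chain of pivotal edges. Let $\beta<\beta_c$ and let $Z\subseteq V$. For a finite set $W$, let $\mu_y^W$ be the measure on $Z$ with weights $\tau^W(y,z)$. Write $|\mu_y^W|$ for its mass and $\bar\mu_y^W$ for its normalization. Given a seminorm $\|\cdot\|_*$ on $\ell^1(Z)$ and $r\ge1$, define
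\[
\mathcal E_r(W)=\sum_{y:\,d(y,W)\le r}\ \sum_{y'\sim y}\min\bigl\{|\mu_y^W|,|\mu_{y'}^W|\bigr\}\,\bigl\|\bar\mu^W_y-\bar\mu^W_{y'}\bigr\|_*^2,
\]
where terms involving a zero measure are omitted.

\begin{lemma}\label{lem:chain}
Let $\beta<\beta_c$ and $u\in Z$.
\begin{enumerate}
\item If $Z$ is finite and $\|\mu\|_*=\|\mu\|_1$, then $\phi[\mathcal E_r(K_u)]\le C^r\log|Z|\sum_{z\in Z}\tau(u,z)$.
\item If $f$ is bounded and $\|\mu\|_*=|\mu(f)|$, then $\phi[\mathcal E_r(K_u)]\le C^r\sum_{z\in Z}\tau(u,z)f(z)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\omega,\zeta)$ have the law $\bP$ proportional to $\phi(d\omega)\one(\zeta\in Z\cap K_u)$. List the pivotal edges $e_1,\dots,e_k$ for $u\lra\zeta$ in order, oriented away from $u$. For $i\le k$ let $X_i=(W_i,e_i)$, where $W_i$ is the cluster of $u$, as a subgraph, after $e_i$ is closed. For $i>k$ let $X_i=(K_u,\zeta)$. Each $X_i$ determines the earlier ones, so the conditional laws $\nu_i$ of $\zeta$ given $X_i$ form a martingale. Let
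\[
\Sigma=\sum_{i\ge1}\bE\|\nu_{i+r+1}-\nu_i\|_*^2.
\]
In the first case, Pinsker's inequality bounds the $i$th term by twice the decrease in the conditional entropy of $\zeta$, so that $\Sigma\le2(r+1)\log|Z|$. In the second case, $\Sigma\le(r+1)\bE f(\zeta)^2$ by orthogonality.

Fix a finite connected subgraph $W\ni u$ and an edge $e$ from $W$ to a vertex $a\notin W$. This pair determines the index $i$ for which $X_i=(W,e)$ is possible. Put $w=p/(1-p)$. Opening a bridge multiplies the weight of a configuration by $w/q$, so
\begin{equation}\label{eq:node}
\bP\bigl(X_i=(W,e)\bigr)\sum_{z\in Z}\tau(u,z)=\frac wq\,\phi(K_u=W)\,|\mu_a^W|.
\end{equation}
Given $X_i=(W,e)$, the configuration off $W$ and the target have law proportional to $\phi_{G\setminus W}(d\omega)\one(a\lra\zeta\in Z)$. In particular $\nu_i=\bar\mu_a^W$.

Let $\Gamma$ be a path of length at most $r$ in $G\setminus W$ from $a$ to a vertex $y$. For a configuration $\omega$ on $G\setminus W$, put
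\[
\xi(\omega,z)=\one(\Gamma\subseteq\omega)\sum_{\Gamma'\subseteq\Gamma}w^{-|\Gamma'|}q^{k(\omega\setminus\Gamma')-k(\omega)}\one(y\lra z\text{ in }\omega\setminus\Gamma'),
\]
where the exponent of $q$ is the number of additional clusters created by closing the edges of $\Gamma'$. Then $0\le\xi\le(1+q/w)^r$, and $\xi$ vanishes unless $a\lra z$. A change of variables gives $\phi_{G\setminus W}[\xi(\cdot,z)]=\tau^W(y,z)$.

On the event $X_i=(W,e)$, the variable $\xi=\xi(\omega,\zeta)$ is determined by $X_{i+r+1}$. This is clear if $X_{i+r+1}=(K_u,\zeta)$. Otherwise $X_{i+r+1}=(W',e')$, and an open path of length at most $r$ from $a$ cannot cross $e'$. So $\Gamma$ is open if and only if it lies in $W'$. The rest of the cluster, which contains $\zeta$, is attached to $W'$ only by $e'$, and so each term of $\xi$ can be computed from $(W',e')$.

It follows that $\mu_y^W=|\mu_a^W|\,\bE[\xi\nu_{i+r+1}\mid X_i=(W,e)]$, and Jensen's inequality gives
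\[
|\mu_y^W|\,\|\bar\mu_y^W-\bar\mu_a^W\|_*^2\le C^r|\mu_a^W|\,\bE\bigl[\|\nu_{i+r+1}-\nu_i\|_*^2\bigm|X_i=(W,e)\bigr].
\]
For each term of $\mathcal E_r(W)$, let $e$ be the last edge of a shortest path from $y$ to $W$, and apply this bound to both $y$ and $y'$. Each $e$ is used for at most $D^{r+1}$ terms. Summing over $(W,e)$ and using \eqref{eq:node}, we obtain $\phi[\mathcal E_r(K_u)]\le C^r\Sigma\sum_{z\in Z}\tau(u,z)$.
\end{proof}

The following estimate takes the place of the two-point bound of \cite[Theorem 1.3]{Htrees}.

\begin{prop}\label{prop:log}
For every finite set $A$ with $|A|\ge3$, we have $\sum_{x\in A}\tau_{p_c}(0,x)\le C(\log|A|)^C$.
\end{prop}

\begin{proof}
By left-continuity it suffices to prove a bound uniform in $\beta<\beta_c$. Let $\Phi(n)=\max_{|A|\le n}\sum_{x\in A}\tau(0,x)$, so that $1\le\Phi(n)\le\min\{n,\chi\}$. Let $k$ be a constant to be chosen. Since $\chi<\infty$, some $n\ge3$ maximizes $\Phi(n)/(\log n)^k$. This ratio is at most $n$. It therefore suffices to show that it is at most $1$ when $n$ is sufficiently large in terms of $G$, $q$ and $k$. The constants $C$ below do not depend on $k$.

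Write $\Phi=\Phi(n)$ and $\Phi^*=\Phi(n^7)$, so that $\Phi^*\le7^k\Phi$. Let $\varphi_y=(\tau(y,\cdot)-1/(2n))_+$, with support $A_y$. Then $\|\varphi_y\|_1\ge\Phi/2$. Also $|A_y|\le n^3$, since otherwise $n^2/2\le\Phi^*\le7^kn$.

We first show that $\varphi_y$ varies appreciably with $y$. Since $G$ has exponential growth, balls of some radius $L\le C\log n$ contain at least $2n^3$ vertices. By symmetry of $\tau$ we have $\sum_v\|\varphi_y\wedge\varphi_v\|_1\le n^3\|\varphi_y\|_1$. Hence some $v$ within distance $L$ of $y$ has $\|\varphi_y-\varphi_v\|_1\ge\|\varphi_y\|_1$. Consider a geodesic from $y$ to $v$, and recall that the functions $\varphi_v$ all have the same mass. By transitivity, we can choose for every $y$ a neighbour $y'$ such that
\begin{equation}\label{eq:variation}
\|(\varphi_y-\varphi_{y'})_+\|_1=\|(\varphi_{y'}-\varphi_y)_+\|_1\ge\frac\Phi{4L}.
\end{equation}

We next show that this variation often survives the deletion of $K_0$. Let $r$ be the least integer with $\rho^r\le(\log n)^{-5}$. Let $Z$ be the union of the sets $A_y$ with $d(y,A_0)\le r+1$, so that $|Z|\le n^7$. Define
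\[
\operatorname{loss}(y)=\sum_{v\in\{y,y'\}}\sum_{z\in Z}\bigl(\tau(v,z)-\tau^{K_0}(v,z)\bigr).
\]
We apply \eqref{eq:Markov} and Theorem~\ref{thm:four}, together with the bounds $S\log^3(e/S)\le C(\log n)^3(S+n^{-11})$ and $\sum_{z\in Z}\sqrt{\tau(v,z)\tau(x,z)}\le\Phi^*$. This gives
\begin{align*}
\sum_{x\in A_0}\sum_yP^r(x,y)\,\phi\bigl[\one(x\in K_0)\operatorname{loss}(y)\bigr]
&\le C(\log n)^3\Bigl(\Phi^*\sum_{x,y\in Z}P^r(x,y)\sqrt{\tau(0,x)\tau(0,y)}+\frac1n\Bigr)\\
&\le C(\log n)^3\Bigl(\rho^r(\Phi^*)^2+\frac1n\Bigr)\le\frac{C\,49^k\Phi^2}{(\log n)^2}.
\end{align*}
Without the factor $\operatorname{loss}(y)$, the left side is at least $\Phi/2$. Call $y$ \textbf{good} if $d(y,A_0\cap K_0)\le r$ and $\operatorname{loss}(y)\le\Phi/(8L)$. Since $\sum_xP^r(x,y)=1$, Markov's inequality shows that the expected number of good vertices is at least $\Phi/4$ when $n$ is large.

Let $y$ be good, and write $\mu=\mu_y^{K_0}$ and $\mu'=\mu_{y'}^{K_0}$. Both masses lie in $[\Phi/4,\Phi^*]$. If $|\mu|\le|\mu'|$ then $\bar\mu-\bar\mu'\ge(\mu-\mu')/|\mu'|$. Summing over the set where $\varphi_y>\varphi_{y'}$ and using \eqref{eq:variation} gives
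\[
\|\bar\mu-\bar\mu'\|_1\ge\frac1{\Phi^*}\Bigl(\frac\Phi{4L}-\frac\Phi{8L}\Bigr)\ge\frac1{8L\,7^k}.
\]
The case $|\mu'|\le|\mu|$ is symmetric. The first part of Lemma~\ref{lem:chain} now yields
\[
\frac{\Phi^2}{16}\,(8L\,7^k)^{-2}\le\phi[\mathcal E_r(K_0)]\le C^r\,7^{k+1}\Phi\log n.
\]
Since $r\le C\log\log n$, we obtain $\Phi\le C\,343^k(\log n)^{k_0}$ with $k_0$ independent of $k$. Taking $k=k_0+1$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:norm}
If $\beta<\beta_c$ then $\chi\le C(\beta_c-\beta)^{-1}$ and $\|T\|^2\le C\chi$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:log}, $\tau_{p_c}(0,\cdot)\in\ell^s$ for every $s>1$. Young's inequality for kernels shows that $T_{p_c}$ maps $\ell^s$ boundedly to $\ell^{s'}$ whenever $1\le s<s'$. In particular $T_{p_c}^j\one_0\in\ell^2$ for every $j$. Let $Q=P^r$ and
\[
B(y,v)=\tau(y,v)\,(QT^2)(y,v).
\]
The row and column sums of $B$ are $(QT^3)(0,0)$ and $(TQT^2)(0,0)$. Both are at most $\delta:=C\rho^r$, and hence $\|B\|\le\delta$. We take $r$ to be a large constant, independent of $\beta$, so that $\delta$ is as small as we need.

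Write $\chi^W(y)=\sum_z\tau^W(y,z)$. Lemma~\ref{lem:diagrams} gives
\[
\phi\Bigl[\sum_y(Q\one_{K_0})(y)\,\chi^{K_0}(y)\Bigr]\ge\chi^2\bigl(1-C(TQT^2)(0,0)\bigr)\ge\frac{\chi^2}2.
\]
Follow a shortest path from each $y$ to $K_0$. The sum inside the expectation is then at most $C^r\sum_{(a,b)}\chi^{K_0}(b)$, where $(a,b)$ ranges over the edges leaving $K_0$. By \eqref{eq:derivative} and Fatou's lemma, the expectation of this last sum is at most $d\chi/d\beta$ for almost every $\beta$. Integrating the resulting inequality $d\chi/d\beta\ge c\chi^2$ proves the first claim.

For the second, let $f\ge0$ be finitely supported. Put $\psi=Tf/\chi$ and $\psi^W=T^Wf/\chi^W$, where $T^W$ is the matrix with entries $\tau^W$. For each $y$, define the law $\bP_y$ of a random set $W$ by
\[
\bE_y[H(W)]=\frac1\chi\sum_u\phi\bigl[(Q\one_{K_u})(y)H(K_u)\bigr].
\]
Apply the second part of Lemma~\ref{lem:chain} with $Z=V$ and sum over $u$. Since $(Q\one_W)(y)\le\one(d(y,W)\le r)$, we get
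\begin{equation}\label{eq:energy}
\sum_y\sum_{y'\sim y}\bE_y\Bigl[\min\{\chi^W(y),\chi^W(y')\}\bigl(\psi^W(y)-\psi^W(y')\bigr)^2\Bigr]\le C^r\|f\|^2.
\end{equation}
By \eqref{eq:tree}, $\bP_y(v\in W)\le C(QT^2)(y,v)$. So for $x\in\{y,y'\}$, \eqref{eq:deletion} gives
\[
\bE_y\bigl[1-\chi^W(x)/\chi\bigr]\le C\delta,\qquad\bE_y\bigl[\psi(x)-T^Wf(x)/\chi\bigr]\le C(B\psi)(y).
\]
These four random variables are non-negative. With probability at least $1/2$, none exceeds eight times its mean. On that event $\chi^W(x)\ge\chi/2$ and $|\psi^W(x)-\psi(x)|\le C\delta\psi(x)+C(B\psi)(y)$ for both values of $x$. The left side of \eqref{eq:energy} is therefore at least
\[
\frac\chi4\Bigl(\frac12\sum_y\sum_{y'\sim y}(\psi(y)-\psi(y'))^2-C\delta^2\|\psi\|^2\Bigr)\ge\frac\chi4\bigl(D(1-\rho)-C\delta^2\bigr)\|\psi\|^2.
\]
For small $\delta$ this is at least $c\|Tf\|^2/\chi$, as required.
\end{proof}

To compare the two boundary conditions, add a \textbf{ghost vertex} $g$ joined to every vertex with coupling $h$. Let $m_\Lambda(\beta,h)$ be the probability that $0\lra g$ in the model on $\Lambda\cup\{g\}$, for a finite set $\Lambda\ni0$. Let $m(\beta,h)$ be its increasing limit as $\Lambda\uparrow V$.

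\begin{lemma}\label{lem:wired}
For all $\beta,h>0$, we have $\theta^\wi\le m(\beta,h)$.
\end{lemma}

\begin{proof}
Let $\Lambda_n$ be the ball of radius $n$ about $0$. Let $M(s)$ be the probability that $0\lra g$ in the model on $\Lambda_n\cup\{g\}$ with ghost couplings $h$ on $\Lambda_{n-1}$ and $s$ on $\Lambda_n\setminus\Lambda_{n-1}$. Then $\theta^\wi\le M(h+D\beta)$, while $M(h)=m_{\Lambda_n}$ and $M(0)\ge m_{\Lambda_{n-1}}$. By Corollary~\ref{cor:GHS}, $M$ is concave, so
\[
\theta^\wi\le m_{\Lambda_n}+\frac{D\beta}h\bigl(m_{\Lambda_n}-m_{\Lambda_{n-1}}\bigr).
\]
The right side converges to $m(\beta,h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
If $\beta<\beta_c$ then $m(\beta,h)\le\chi h$ by \eqref{eq:GHS}, and so $\theta^\wi=0$ by Lemma~\ref{lem:wired}. Thus $p_c^\wi=p_c^\fr$.

In finite volume, \eqref{eq:Lebowitz} gives $d\|T\|/d\beta\le D\|T\|^2$, for the operator norm on either $\ell^1$ or $\ell^2$. Integrating and passing to the limit, we find that
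\begin{equation}\label{eq:open}
\|T_{\beta+t}\|^{-1}\ge\|T_\beta\|^{-1}-Dt\qquad\text{for all }\beta,t\ge0
\end{equation}
in both norms. By Lemma~\ref{lem:norm}, the $\ell^2$ norm satisfies $\|T_{\beta_c-\eps}\|^{-1}\ge c\sqrt\eps$. Taking $t=2\eps$ with $\eps$ small shows that $T_{\beta_c+\eps}$ is bounded.

For $\beta_c<\beta\le\beta_c+\eps$, ergodicity and finite energy imply that there is either almost surely one infinite cluster or almost surely infinitely many. In the former case FKG would give $\tau(x,y)\ge(\theta^\fr)^2$ for all $x,y$, which is incompatible with boundedness.
\end{proof}

\section{Critical exponents and continuity}\label{sec:exponents}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
The triangle diagram is at most $\|T_{p_c}\|^3$. The upper bound on $\chi$ is in Lemma~\ref{lem:norm}, and the lower bound follows from \eqref{eq:open} for the $\ell^1$ norm.

To bound the volume, work in a finite subgraph and explore $K_0$ as in Lemma~\ref{lem:diagrams}. Fix a history with discovered set $W$, merge $W$ into a vertex $o$, and suppose that the next edge leads to $v$. This edge is open with conditional probability $\pi=p(1+(q-1)m_v)/q$, which is bounded away from $0$ and $1$. The first bound in \eqref{eq:GHS} gives $m_b\le C(T\one_W)(b)$ for all $b$, and the second then gives
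\[
|d\pi/d\beta|\le C+C(T_{p_c}^2\one_W)(v).
\]
Since $T_{p_c}$ is bounded, the squares of these bounds sum to at most $C|K_0|$ along any complete history. By the chain rule, the relative entropy of the law of the exploration at $\beta_c-\eps$ with respect to its law at $\beta_c$ is at most $C\eps^2\chi_{\beta_c-\eps}\le C\eps$. Relative entropy dominates squared Hellinger distance, so
\[
\phi_{\beta_c}(|K_0|\ge n)\le2\phi_{\beta_c-\eps}(|K_0|\ge n)+C\eps\le\frac C{\eps n}+C\eps.
\]
Taking $\eps=n^{-1/2}$ and passing to infinite volume proves the upper bound.

By \eqref{eq:tree}, the second moment of $|K_0|$ is at most $C\chi^3$. Together with the upper bound and Cauchy--Schwarz, this gives
\[
\chi_\beta\le C\sqrt n+C\bigl(\chi_\beta^3\,\phi_{\beta_c}(|K_0|\ge n)\bigr)^{1/2}
\]
for $\beta<\beta_c$. The lower bound follows on taking $\beta_c-\beta$ to be a small multiple of $n^{-1/2}$.
\end{proof}

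Theorem~\ref{thm:continuity} needs an argument that distinguishes $q<2$ from $q=2$. We will prove a quantitative form of the concavity of $m$ in $h$.

Consider the model on $\Lambda\cup\{g\}$ with $0<h\le1$, and use the notation of Section~\ref{sec:ineq} with $o=g$. We keep $\tau$ for the two-point function of $G$ without the ghost. As in \cite{BGJ,CM}, colour the cluster of $g$ red, and colour each other cluster independently, red with probability $1/q$ and blue otherwise. Let $s_x$ be the indicator that $x$ is red, and let $\E$ denote joint expectation. A coloured configuration has weight $(q-1)^{\#\text{blue clusters}}\prod_ew_e^{\omega_e}$, where $w_e=p_e/(1-p_e)$. Consequently, given the colours and the blue edges, the edges between red vertices are open independently with probabilities $p_e$. Moreover, increasing $J_{gx}$ by $\delta$ tilts the law of the colours by $e^{q\delta s_x}$, and
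\[
\E s_x=\frac{1+(q-1)m_x}q,\qquad\Cov(s_x,s_y)=\frac{q-1}{q^2}R_{xy}.
\]

Explore the cluster of $g$ one edge at a time. When an edge $e$ leading to an undiscovered vertex $v=v(e)$ is about to be examined, put
\[
b_e(x)=w_e\bigl(\E[s_x\mid s_v=1,\text{ past}]-\E[s_x\mid\text{past}]\bigr).
\]
By \eqref{eq:GHS}, $0\le b_e(x)\le C\tau(x,v)$. Starting from a function $f:\Lambda\to[0,\infty)$, we update $f$ at each step by making a \textbf{deposit} of size $\sum_xf(x)b_e(x)$ at $v$, that is, by adding this amount to $f(v)$. Let $\hat f$ be the final function, which depends linearly on the initial one. Write $\hat f(W)=\sum_{x\in W}\hat f(x)$. Let $\mathcal F$ be the event $\{0\not\lra g\}$, and let $\mathcal I$ be the event that every edge at $0$ is closed.

\begin{lemma}\label{lem:transport}
For every $f\ge0$,
\begin{equation}\label{eq:first}
\sum_xf(x)R_{x0}=\E[\hat f(K_0);\mathcal F].
\end{equation}
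If $f\equiv1$ and $f_0$ is the indicator of $0$, then
\begin{align}
\E[\hat f(0);\mathcal I]&=\phi(\mathcal I)-(q-1)\sum_x\Cov(\one_{\mathcal I},\one_{x\lra g}),\label{eq:isolated}\\
-\frac{\partial^2m_\Lambda}{\partial h^2}&\ge(2-q)\,\E\sum_W\hat f_0(W)\hat f(W)^2,\label{eq:third}
\end{align}
where the last sum is over the clusters not containing $g$.
\end{lemma}

\begin{proof}
If $q=1$ there are no deposits and the claims are immediate, so let $q>1$. Consider a single step, conditionally on the past, and let $f$ be the current function. Put
\[
X=\sum_xf(x)(s_x-\E s_x),\qquad a=\E[X\mid s_v=1]\ge0,\qquad\eta=\frac{p_es_v-\omega_e}{1-p_e}.
\]
The variable $\eta$ vanishes if $s_v=0$. Given $s_v=1$, it has mean zero and is independent of the colours and the blue edges.

On $\{\omega_e=1\}$, the variable $X+a\eta$ equals $X-a$ and has conditional mean zero. It therefore also has conditional mean zero on $\{\omega_e=0\}$, where it equals $X+aw_es_v$. The deposit has size $aw_e$, so $X+a\eta$ is precisely the variable that takes the place of $X$ after the step. When the exploration ends, this variable is $\sum_W\hat f(W)(s_W-1/q)$, where $s_W$ is the common value of $s$ on $W$.

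If $Y$ is a function of the colours and the blue edges, then $\E[\eta Y]=0$, so $\E[XY]$ is conserved. Taking $Y=s_0$ gives \eqref{eq:first}, and taking $Y=(1-s_0)\one_{\mathcal I}$ gives \eqref{eq:isolated}.

For three non-negative functions, with associated $X_i$ and $a_i$, the bound $\eta\ge-1$ gives
\[
\E\prod_{i=1}^3(X_i+a_i\eta)-\E\prod_{i=1}^3X_i=a_1a_2a_3\,\E[\eta^2(3+\eta)]\ge0.
\]
So third moments do not decrease during the exploration. For the functions $f_0,f,f$, the initial third moment is $(q-1)q^{-3}\,\partial^2m_\Lambda/\partial h^2$. The final one is $(q-1)(q-2)q^{-3}\,\E\sum_W\hat f_0(W)\hat f(W)^2$. This proves \eqref{eq:third}.
\end{proof}

We now pass to infinite volume, with $\beta<\beta_c$ fixed. Since $R\le\tau$ and $\chi<\infty$, the derivatives $\partial m_\Lambda/\partial h$ converge to a positive non-increasing function $m'$ with $m(\beta,h)=\int_0^hm'$. We write $m''$ for its derivative, which exists almost everywhere.

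\begin{lemma}\label{lem:invariant}
Let $G$ be unimodular and $\beta<\beta_c$. For almost every $h\in(0,1]$, the infinite-volume model can be coupled with a random function $\hat f\ge0$ such that, for every $n>0$,
\begin{gather}
m'\le\E[\hat f(K_0);\mathcal F],\qquad\qquad -m''\ge(2-q)\,\E\bigl[\hat f(K_0)^3/|K_0|;\mathcal F\bigr],\label{eq:moments}\\
\E[\hat f(K_0);\mathcal F,|K_0|\le n]\le C\sqrt n\,(1+mm').\label{eq:small}
\end{gather}
\end{lemma}

\begin{proof}
We first make the exploration invariant. Couple the finite-volume configurations so that they increase to the infinite-volume configuration $\omega$, and give the edges independent uniform labels. Explore breadth-first from $g$, using the labels to order the edges in each generation. The intrinsic distance from $g$ to any given vertex is eventually constant as $\Lambda\uparrow V$. Hence, for each edge $e$, the state of the exploration when $e$ is examined is eventually constant on each finite set.

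Conditioning on $s_v=1$ amounts to merging $v$ with $g$. Thus $b_e(x)$ is a constant multiple of the difference between two probabilities that $x\lra g$. By monotonicity and \eqref{eq:GHS}, the state within distance $j+1$ of $x$ determines each of these up to an error of $C\sum_{y:\,d(x,y)\ge j}\tau(x,y)$, which tends to zero with $j$. So $b_e(x)$ converges almost surely. The limit does not depend on the exhaustion, and is therefore an equivariant function of $\omega$ and the labels.

Let $f_x$ be the indicator of $x$. In finite volume we have $\hat f_x=\sum_{k\ge0}\hat f_x^{(k)}$, where $\hat f_x^{(0)}=f_x$ and
\[
\hat f_x^{(k)}(y)=\sum b_{e_1}(x)\,b_{e_2}(v(e_1))\cdots b_{e_k}(v(e_{k-1}))\le C^kT^k(x,y).
\]
Here the sum is over sequences of edges examined in the order $e_1,\dots,e_k$, with $v(e_k)=y$. Use the same formula in infinite volume, and put $\hat f^{(k)}=\sum_x\hat f_x^{(k)}$ and $\hat f=\sum_k\hat f^{(k)}$. For each $k$ and $y$, the finite-volume variables $\hat f^{(k)}(y)$ converge boundedly.

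We next prove \eqref{eq:small}, beginning in finite volume. Each deposit at $0$ is determined by the past. Given that past, $\mathcal I$ has probability at least $c$, and so $\E\hat f(0)\le C\,\E[\hat f(0);\mathcal I]$. The function $\one_{\mathcal I}+\sum_{e\ni0}\omega_e$ is increasing, so by FKG
\[
-\Cov(\one_{\mathcal I},\one_{x\lra g})\le\sum_{e\ni0}\Cov(\omega_e,\one_{x\lra g})=\sum_{e\ni0}\frac{p_e}q\,\partial_em_x.
\]
Using \eqref{eq:isolated}, \eqref{eq:GHS} and $hm'\le m\le1$, we obtain
\begin{equation}\label{eq:total}
\limsup_{\Lambda\uparrow V}\E\hat f(0)\le C(1+mm').
\end{equation}
Given the cluster of $g$, the rest of the configuration is dominated by $\phi_{\beta_c}$. By Theorem~\ref{thm:triangle}, $\E[\hat f(0)|K_0|;\mathcal F,|K_0|\le n]\le C\sqrt n\,\E\hat f(0)$. Fatou's lemma and the mass-transport principle now give \eqref{eq:small}.

In finite volume, \eqref{eq:first} applied conditionally shows that a unit deposit at $v$, together with the later deposits that it causes, contributes at most $\tau(v,0)$ to $\E[\hat f(K_0);\mathcal F]$. Hence, for every $j\ge1$,
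\[
\frac{\partial m_\Lambda}{\partial h}\le\sum_{k<j}\E[\hat f^{(k)}(K_0);\mathcal F]+\sum_v\tau(v,0)\,\E\hat f^{(j)}(v).
\]
By dominated convergence and invariance, $m'\le\E[\hat f(K_0);\mathcal F]+\chi\,\E\hat f^{(j)}(0)$ in infinite volume. The last term tends to zero as $j\to\infty$, since $\E\hat f(0)<\infty$ by \eqref{eq:total}. This proves the first inequality in \eqref{eq:moments}.

Finally, \eqref{eq:third} and Fatou's lemma give $-m''\ge(2-q)\,\E\sum_W\hat f_0(W)\hat f(W)^2$ for almost every $h$. By two applications of the mass-transport principle, this expectation equals
\[
\E\bigl[\hat f(0)\hat f(K_0)^2;\mathcal F\bigr]=\E\bigl[\hat f(K_0)^3/|K_0|;\mathcal F\bigr].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuity}]
Let $\beta<\beta_c$ and put $A=\sup_{0<h\le1}m(\beta,h)^2/h$, so that $A\le\chi<\infty$. We claim that $A\le C$.

Take $n=\eps/m^2$ in Lemma~\ref{lem:invariant}, where $\eps$ is a small constant. By \eqref{eq:moments}, \eqref{eq:small} and H\"older's inequality,
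\[
m'\le\frac Cm+2\,\E[\hat f(K_0);\mathcal F,|K_0|>n]\le\frac Cm+C\,|m''|^{1/3}\,\E\bigl[|K_0|^{1/2};\mathcal F,|K_0|>n\bigr]^{2/3}.
\]
This is where we use that $q<2$. By Theorem~\ref{thm:triangle}, each dyadic range of cluster sizes contributes at most $C$ to the last expectation. The sizes above $(m/h)^2$ contribute at most $1$ in total, since $\E[|K_0|;\mathcal F]\le m'\le m/h$ by \eqref{eq:GHS}. So the expectation is at most $C\log(2+A)$. It follows that, with $c_A=c/\log^2(2+A)$, for almost every $h\in(0,1]$ we have
\[
\frac1{m'}\ge c_Am\qquad\text{or}\qquad\Bigl(\frac1{m'}\Bigr)'\ge c_Am'.
\]
The function $1/m'-c_Am$ is the sum of a non-decreasing function and a Lipschitz function. It is positive near zero, and its derivative is non-negative almost everywhere on the set where it is negative. It is therefore never negative. Integrating $c_Amm'\le1$ gives $A\le C\log^2(2+A)$, which proves the claim. By left-continuity,
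\[
m(\beta_c,h)\le C_0\sqrt h\qquad\text{for all }0<h\le1
\]
and some constant $C_0$. In particular $\theta^\wi(p_c)=0$ by Lemma~\ref{lem:wired}.

It remains to move above $\beta_c$. In finite volume and for every $\beta$, \eqref{eq:GHS} gives
\[
\frac{\partial m_x}{\partial\beta}\le D\Bigl(\max_ym_y\Bigr)\frac{\partial m_x}{\partial h}.
\]
Let $h\le1$ and $M=2C_0\sqrt h$. Along the line $s\mapsto(\beta_c+s,\,h-DMs)$, each $m_x$ starts below $M$ and is non-increasing as long as $\max_ym_y\le M$. So all of them stay below $M$. Taking $s=h/(2DM)$ and applying Lemma~\ref{lem:wired}, we find that at $\beta=\beta_c+s$,
\[
\theta^\wi\le m(\beta_c+s,h/2)\le M=8DC_0^2\,s.
\]
Every sufficiently small $s>0$ arises in this way. Since $\theta^\fr\le\theta^\wi$, the lower bound in \eqref{eq:sharp} completes the proof.
\end{proof}

\end{document}
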